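\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorema}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\nc}{\nleftrightarrow}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[Roughness of tilted interfaces]{Roughness of tilted interfaces in supercritical percolation and random-cluster models}
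\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a random-cluster measure on a cylinder of width $L$ in $\Z^3$ be conditioned on the absence of open paths between the two parts into which a plane divides the boundary. In this paper, we prove that the resulting interface is rough for typical slopes. Outside a set of slopes of arbitrarily small measure, with probability at least $1-e^{-L}$, every separating surface of closed edges lies at mean distance at least $c\sqrt{\log L}$ from the plane. For almost every slope, a bounded mean distance has probability at most $e^{-cL^2}$. The results hold for Bernoulli percolation at every $p>p_c$, and for every cluster weight $q\geq1$ above the slab threshold. An application to the Potts model is included.
\end{abstract}

\section{Introduction}

Let $Q:=\{1,\dots,L\}^2$, and consider the wired random-cluster measure $\phi$ with parameters $p\in(0,1)$ and $q\geq1$ on the cylinder $\Lambda:=Q\times\Z$. A slope $\theta\in\Theta:=[-1,1]^2$ and an offset $t\in\R$ determine the lattice half-space
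\[
\HH\;:=\;\{(x,z)\in\Z^2\times\Z\;|\;z>\theta\cdot x+t\}.
\]
Up to a symmetry of $\Z^3$, every orientation of the plane arises in this way. The \emph{Dobrushin measure} $\mu_{L,\theta,t}$ is $\phi$ conditioned on the event that no open path joins $\partial\Lambda\cap\HH$ to $\partial\Lambda\setminus\HH$. For $q=1$ this is bond percolation conditioned to contain a spanning surface of closed edges. For integer $q\geq2$ it represents the Potts model with two different colours on the boundary.

A configuration usually contains many separating surfaces, and we measure the one closest to the plane. Call a \emph{cut} any union $U$ of open clusters with $U\cap\partial\Lambda=\HH\cap\partial\Lambda$, so that all edges leaving $U$ are closed. We set
\begin{equation}\label{eq: vol}
\Vol\;:=\;\min\big\{|(U\,\triangle\,\HH)\cap\Lambda|\;:\;U\text{ is a cut}\big\}.
\end{equation}
Thus $\Vol/L^2$ is a lower bound for the mean vertical distance between the plane and the interface, however the latter is defined.

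\medskip

It is known that the horizontal interface is \emph{rigid} when $p$ is close to $1$, so that its displacement stays bounded as $L\to\infty$. This was proved by Dobrushin \cite{Dob} for the Ising model and by Gielis and Grimmett \cite{GG} for all $q\geq1$; see \cite{CL} for finer results. A tilted interface is instead expected to be \emph{rough} at every temperature, with the fluctuations of a planar Gaussian free field \cite{Vel,Giu,LL}. For height functions, roughness was proved at irrational slopes by Sheffield \cite{She}, and at high temperature in \cite{LO,OS}. These results concern surfaces without overhangs. The closest work to ours is the recent paper of Laslier and Lubetzky \cite{LL}, who obtain the free field limit for the Ising model on tilted tori, for positive slopes and at sufficiently low temperature, by a renormalization around the dimer model. As they point out, even qualitative roughness of a tilted Ising interface was open before their work. We know of no earlier roughness result for percolation or for $q\neq2$, at any slope and any supercritical $p$.

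\medskip

Our only hypothesis is the local uniqueness property (LU) of Definition \ref{def: LU}. It holds for every $p>p_c$ when $q=1$ or $q=2$, and above the slab threshold for every $q\geq1$. In particular, it covers the whole supercritical phase of percolation. The first main result is a bound in finite volume:

\begin{theorema}\label{thm 1}
Let $q\geq1$ and $p\in(0,1)$ satisfy {\rm(LU)}. For every $\delta>0$ there is $C_\delta$ such that, for all $y\geq1$ and $L\geq e^{C_\delta y^2}$, the inequality
\[
\sup_{t\in\R}\;\mu_{L,\theta,t}\big(\Vol\leq yL^2\big)\;\leq\;\exp\big(-e^{-C_\delta y^2}L^2\big)
\]
holds for all $\theta\in\Theta$ outside a set of Lebesgue measure at most $\delta$.
\end{theorema}

\noindent
The choice $y^2=C_\delta^{-1}\log L$ shows that $\Vol\geq c_\delta L^2\sqrt{\log L}$ with probability at least $1-e^{-L}$. This is the order predicted by the free field, and so is the form $e^{-Cy^2}$ of the cost of confinement per unit area (compare \cite{BEF}). The exceptional set depends on $L$ and $y$. Our second main result concerns a fixed slope:

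\begin{theorema}\label{thm 2}
Under the assumptions of Theorem \ref{thm 1}, for Lebesgue-almost every $\theta\in\Theta$ and every $y<\infty$,
\[
\limsup_{L\to\infty}\;\frac1{L^2}\,\log\;\sup_{t\in\R}\;\mu_{L,\theta,t}\big(\Vol\leq yL^2\big)\;<\;0.
\]
In particular, $\Vol/L^2\to\infty$ in probability for almost every slope.
\end{theorema}

By \cite{GG}, the slope $\theta=0$ is exceptional when $p$ is close to $1$. We do not prove that it is the only exceptional slope, and we obtain neither upper bounds nor a scaling limit. For $q=2$ at low temperature and positive slopes, the description in \cite{LL} is much more precise than ours.

\medskip

The proofs are not perturbative. We confine the interface near a surface $g$ by placing sparse marks of opposite signs on its two sides. A correlation inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK} shows that the free energy is submodular in $g$. After an average over the offset it is also invariant under all vertical shifts, and hence its Hessian is the Laplacian of an electrical network. Since the free energy is $O(L^2)$ at every slope, the stiffness of this network is bounded on average over $\theta$. This is carried out in Section \ref{sec: free energy}. In Section \ref{sec: entropy} we show that bounded stiffness forces a fixed loss of entropy at each dyadic density of marks, and we add these losses. The finite clusters along the interface could in principle compensate for them. This is excluded by a tail estimate under the conditioned measure, proved in the appendix.

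Section \ref{sec: limit} deals with the limit $L\to\infty$ and transfers both theorems to the Potts model.

\section{Conditioned random-cluster measures}

In this section, we fix the notation and collect the properties of the conditioned measures that are needed later. We refer to \cite{Gri} for the FKG inequality, the domain Markov property and the comparison of boundary conditions. Throughout, $c,C>0$ are constants depending only on $p$ and $q$.

\smallskip

We write $\partial$ for the outer vertex boundary and $\bar Q:=Q\cup\partial Q$. Let $\Lambda_M:=Q\times\{-M,\dots,M\}$, equipped with all edges having an endpoint in $\Lambda_M$. The wired measure $\phi_M$ gives to a configuration $\omega$ a weight proportional to
\[
p^{\#\text{open edges}}\,(1-p)^{\#\text{closed edges}}\,q^{\#\text{clusters not meeting }\partial\Lambda_M},
\]
and $\phi$ is the limit of $\phi_M$ as $M\to\infty$. It is invariant under vertical translations. Clusters and connections always refer to open paths, without identification of the boundary vertices. The cluster of $u$ is denoted by $\gamma_u$. Given all other edges, an edge is open with probability between $p_0:=p/(p+q(1-p))$ and $p$.

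\begin{definition}\label{def: LU}
Let $B(r):=\{-r,\dots,r\}^3$. A translate of $B(3r)$ is \emph{good} if the configuration restricted to it has a component that meets each translate of $\{1,\dots,r\}^3$ inside it, and contains each open path of diameter at least $r$ inside it. We say that $(p,q)$ has the property (LU) if, under the random-cluster measure on $B(6r)$, the probability that $B(3r)$ is good tends to $1$ as $r\to\infty$, uniformly in the boundary condition.
\end{definition}

\begin{theorem}[\cite{Pis,GM,Bod}]
Let $q\geq1$. Property {\rm(LU)} holds whenever $p$ exceeds the slab threshold $\hat p_c(q)<1$. Moreover, $\hat p_c(q)=p_c(q)$ for $q=1$ and $q=2$.
\end{theorem}

\noindent
The equality $\hat p_c(q)=p_c(q)$ is conjectured for all $q\geq1$. We assume (LU) from now on.

\smallskip

A pair $(A,B)$ of disjoint subsets of $\Lambda\cup\partial\Lambda$ is \emph{admissible} if $\partial\Lambda\subset A\cup B$, the heights in $A$ are bounded below and the heights in $B$ are bounded above.

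\begin{remark}\label{rem: limit}
A whole level of vertical edges is closed with conditional probability at least $(1-p)^{L^2}$. For fixed $L$, cluster sizes therefore have exponential tails, uniformly in $M$. It follows that the expectation of a bounded function of the clusters of finitely many vertices converges as $M\to\infty$. For an admissible pair, the indicator of $\{A\nc B\}$ is such a function. Hence it suffices to prove statements about these functions in $\Lambda_M$, where the top face is added to $A$ and the bottom face to $B$. \hfill$\blacktriangleleft$
\end{remark}

For a set $A$ of vertices, let $\mathcal C_A$ be the set of edges of the open paths starting in $A$.

\begin{theorem}[\cite{BHK}]\label{thm: BHK}
Consider a random-cluster measure with $q\geq1$ on a finite graph, conditioned on $\{A\nc B\}$ for disjoint vertex sets $A,B$. Any two functions of $(\mathcal C_A,\mathcal C_B)$ that are increasing in $\mathcal C_A$ and decreasing in $\mathcal C_B$ have nonnegative covariance.
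\end{theorem}

For sets $A,B$ with $\partial\Lambda_M\subset A\cup B$, put $P(A,B):=\phi_M(A\nc B)$, which is zero if $A\cap B\neq\emptyset$.

\begin{proposition}\label{prop: supermodular}
For any two such pairs one has
\[
P(A,B)\,P(A',B')\;\leq\;P(A\cup A',B\cap B')\,P(A\cap A',B\cup B').
\]
\end{proposition}

\begin{proof}
We may assume that both pairs are disjoint. Encode an arbitrary disjoint pair $(A,B)$ by the function $\eta=1_A-1_B$ on $\Lambda_M\cup\partial\Lambda_M$, and set
\[
W(\eta)\;:=\;\sum_{\omega:\,A\nc B}p^{\#\text{open edges}}(1-p)^{\#\text{closed edges}}\,q^{k(\omega,\eta)},
\]
where $k(\omega,\eta)$ counts the clusters not meeting $(A\cup B)\cap\partial\Lambda_M$. When $\eta$ does not vanish on the boundary, $W(\eta)$ is a fixed multiple of $P(A,B)$. So it is enough to prove that $W(\eta)W(\eta')\leq W(\eta\vee\eta')W(\eta\wedge\eta')$. As $W$ is strictly positive on a product of chains, this need only be checked on the squares obtained by moving two coordinates $u,u'$ by one step. Each such square has a corner $\eta$ with $\eta_u=\eta_{u'}=0$.

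The normalized summands of $W(\eta)$ form the random-cluster measure, conditioned on $\{A\nc B\}$, of the graph in which $A\cap\partial\Lambda_M$ and $B\cap\partial\Lambda_M$ are each contracted to a point. Adding $u$ to $A$ multiplies the summands by
\[
w_u^+\;:=\;1_{\{u\nc B\}}\times\begin{cases}q^{-1}&\text{if }u\in\partial\Lambda_M\text{ and }u\nc A\cap\partial\Lambda_M,\\ 1&\text{otherwise.}\end{cases}
\]
This function is increasing in $\mathcal C_A$ and decreasing in $\mathcal C_B$. The factor $w_u^-$ for adding $u$ to $B$ has the opposite monotonicity. Adding both $u$ and $u'$ to $A$, or both to $B$, gives a factor at least $w_u^+w_{u'}^+$, respectively $w_u^-w_{u'}^-$. Adding $u$ to $A$ and $u'$ to $B$ gives a factor at most $w_u^+w_{u'}^-$. In each case the required inequality follows from Theorem \ref{thm: BHK}.
\end{proof}

The second property says that the clusters of $A$ and $B$ leave little room between them. Its proof is given in the appendix.

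\begin{proposition}\label{prop: thin}
There is an integer $r_0=r_0(p,q)$ with the following property. Let $(A,B)$ be admissible, let $\mu:=\phi(\,\cdot\,|A\nc B)$, and let $\K$ be the union of the clusters meeting $A\cup B$. Then
\begin{enumerate}[{\rm(i)}]
\item $\mu(u\notin\K,\ |\gamma_u|\geq n)\leq C\exp(-cn^{1/3})$ for all $u\in\Lambda$ and $n\geq1$;
\item each translate of $B(r_0)$ inside $\Lambda$ meets $\K$ with probability at least $1/2$.
\end{enumerate}
\end{proposition}

\section{The free energy of a pinned interface}\label{sec: free energy}

In this section, we introduce the marks that confine the interface, and we bound the stiffness of the resulting free energy on average over the slope.

\medskip

Fix a smooth function $\vartheta$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\vartheta'>0$ in between. Fix $R\geq3r_0+3$ such that $R\int_{-1}^0\vartheta\geq8$. For a parameter $h\geq R$ define
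\[
\psi(s)\;:=\;\int_{-\infty}^s\vartheta(r/R)\,\vartheta(3-r/h)\,\dd r.
\]
This function vanishes on $(-\infty,-R]$ and satisfies
\begin{equation}\label{eq: psi}
0\leq\psi'\leq1,\qquad\psi(0)\geq8,\qquad\psi(2h-1)\geq h/2,\qquad\psi\leq5h.
\end{equation}
Moreover $\psi''=\psi_1-\psi_2$, where $\psi_1(s)=R^{-1}\vartheta'(s/R)$, and $0\leq\psi_2\leq C/h$ is supported in $[2h,4h]$. The constants $c,C$ never depend on $h$.

\begin{definition}
Let $g\colon\bar Q\to\R$ and $\eps\in[0,1]$, and write $s_u:=z-g(x)$ for $u=(x,z)$. A vertex $u\in\partial\Lambda$ has the mark $+$ if $s_u>0$ and the mark $-$ otherwise. A vertex $u\in\Lambda$ receives the mark $\pm$ with probability $1-\exp(-\eps\psi(\pm s_u))$, independently for all vertices and both signs, and independently of $\omega\sim\phi$. Let $Z_\eps(g)$ be the probability that no cluster contains marks of both signs, and let $\nu_{\eps,g}$ be the joint law conditioned on this event. We set
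\[
f_\eps(g)\;:=\;-\log Z_\eps(g),\qquad F_\eps(g)\;:=\;\int_0^1f_\eps(g+t)\,\dd t.
\]
\end{definition}

For $g_\theta(x):=\theta\cdot x$, the measure $\nu_{0,g_\theta+t}$ is $\mu_{L,\theta,t}$. Given the marks, $\omega$ has under $\nu_{\eps,g}$ the law $\phi(\,\cdot\,|A\nc B)$, where $A$ and $B$ are the sets marked $+$ and $-$. These form an admissible pair, so Proposition \ref{prop: thin} applies to $\nu_{\eps,g}$.

\smallskip

The marks can also be summed out. For a cluster $\gamma$ put
\[
a_\gamma:=\eps\sum_{u\in\gamma\cap\Lambda}\psi(s_u),\qquad b_\gamma:=\eps\sum_{u\in\gamma\cap\Lambda}\psi(-s_u),\qquad k_\gamma:=e^{-a_\gamma}+e^{-b_\gamma}-e^{-a_\gamma-b_\gamma},
\]
except that $a_\gamma:=\infty$ or $b_\gamma:=\infty$ if $\gamma$ contains a boundary vertex marked $+$ or $-$, respectively. Then
\[
Z_\eps(g)=\phi(e^{-V}),\qquad V:=-\sum_\gamma\log k_\gamma,
\]
and only finitely many terms of $V$ are nonzero. Under $\nu_{\eps,g}$, let $\sigma_\gamma\in\{+1,-1,0\}$ be the sign of the marks in $\gamma$, with $0$ if there are none, and put $\sigma_u:=\sigma_{\gamma_u}$. Given $\omega$ these signs are independent. Dropping the index $\gamma$, their probabilities are
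\begin{equation}\label{eq: pi}
\pi^+=(1-e^{-a})e^{-b}/k,\qquad\pi^-=(1-e^{-b})e^{-a}/k,\qquad\pi^0=e^{-a-b}/k,
\end{equation}
and one has
\begin{equation}\label{eq: k}
e^{-\min(a,b)}\;\leq\;k\;\leq\;\min\big(1,\,2e^{-\min(a,b)}\big).
\end{equation}
For $\beta\geq0$ supported in $Q$, the derivative in the direction $\beta$ is denoted by $\partial_\beta$, and we define the random variable
\[
Y_\beta(g)\;:=\;\eps\sum_{u=(x,z)\in\Lambda}\beta(x)\,\sigma_u\,\psi'\big(-\sigma_u(z-g(x))\big).
\]

\begin{lemma}\label{lem: f}
The function $f=f_\eps$ has the following properties.
\begin{enumerate}[{\rm(i)}]
\item $f(g+1)=f(g)$ and $f(g\vee g')+f(g\wedge g')\leq f(g)+f(g')$.
\item $0\leq f(g)\leq CL^2$ if $g$ changes by at most $5$ between neighbouring sites.
\item $f$ depends on $g|_{\partial Q}$ only through its integer part, and is smooth in $g|_Q$ and $\eps>0$. With expectation and variance taken under $\nu_{\eps,g}$,
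\begin{gather}
\partial_\beta f=\E\,Y_\beta(g),\qquad\partial_\beta^2f\;\leq\;C\eps\sum_x\beta(x)^2-\Var Y_\beta(g),\label{eq: der g}\\
\eps\,\partial_\eps f\;=\;\eps\,\E\sum_{u\in\Lambda}|\sigma_u|\,\psi(-\sigma_us_u).\label{eq: der eps}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Periodicity is the vertical invariance of $\phi$. For the inequality we work in $\Lambda_M$. Order the pairs $(A,B)$ of marked subsets of $\Lambda_M$ by inclusion in $A$ and reverse inclusion in $B$. Let $\rho_g(A,B)$ be the probability of the pair times the probability that no cluster has both signs, so that $\sum\rho_g=Z_\eps(g)$. Lowering $g$ makes each mark $+$ more likely and each mark $-$ less likely. Together with Proposition \ref{prop: supermodular}, this gives
\[
\rho_g(A,B)\,\rho_{g'}(A',B')\;\leq\;\rho_{g\wedge g'}(A\cup A',B\cap B')\;\rho_{g\vee g'}(A\cap A',B\cup B').
\]
By the four functions theorem \cite{AD}, the same inequality holds for the four sums. Now let $M\to\infty$.

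(ii) Close all edges touching the layer $\{|s_u|<R\}$ and require that no vertex in it has two marks. This has probability at least $e^{-CL^2}$. Every other cluster then lies in $\{s_u\geq R\}$ or in $\{s_u\leq-R\}$, where only one sign occurs.

(iii) The exponential tails of Remark \ref{rem: limit} allow us to differentiate $\phi(\prod_\gamma k_\gamma)$ under the expectation. One computes
\[
\partial_a^2k=-\partial_ak=k\pi^-,\qquad\partial_b^2k=-\partial_bk=k\pi^+,\qquad\partial_a\partial_bk=-k\pi^0.
\]
This yields the two first derivatives. With primes denoting $\partial_\beta$, it also yields
\[
\frac{Z_\eps''}{Z_\eps}\;=\;\E\Big[Y_\beta(g)^2-\eps\sum_u\beta(x)^2|\sigma_u|\psi''(-\sigma_us_u)-2\sum_{\gamma:\,\sigma_\gamma=0}a_\gamma'b_\gamma'\Big].
\]
Since $a'_\gamma\leq0\leq b'_\gamma$ and $\psi''\leq\psi_1$, the bound on $\partial_\beta^2f$ follows.
\end{proof}

\begin{remark}
For irrational $\theta$, the measure $\dd t$ is the invariant measure on the boundary part of the hull of the lattice half-space. It is identified in \cite{PPS}, where averaging against it defines traces per unit area. Here the same average turns the periodicity of $f_\eps$ into the exact invariance $F_\eps(g+t)=F_\eps(g)$ for all real $t$. \hfill$\blacktriangleleft$
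\end{remark}

We shall deform the plane by small bumps. For $C\leq\ell\leq L$, choose $n:=\lfloor L/\ell\rfloor^2$ disjoint squares of side $\ell$ in $Q$. Let $\beta_j\colon\bar Q\to[0,1]$ be supported in the $j$-th square, equal to $1$ on a square of side at least $\ell/3$, and $(C/\ell)$-Lipschitz. For $\alpha\in(0,1]$ and $\xi\in\{-1,1\}^n$ put
\begin{equation}\label{eq: bumps}
v\;:=\;\alpha\sum_{j=1}^n\xi_j\beta_j,\qquad\partial_j:=\partial_{\beta_j},\qquad Y_j:=Y_{\beta_j}.
\end{equation}
Note that $|v|\leq1$, that $v$ is $1$-Lipschitz, and that $v=0$ on $\partial Q$.

\begin{proposition}\label{prop: stiffness}
The function $F=F_\eps$ is convex in $g|_Q$. For every $\xi$, with $f=f_\eps$,
\begin{align}
\int_\Theta\big[F(g_\theta+v)+F(g_\theta-v)-2F(g_\theta)\big]\,\dd\theta&\;\leq\;C\alpha^2n,\label{eq: s1}\\
\int_\Theta\sum_j\big|\partial_jF(g_\theta+v)-\partial_jF(g_\theta)\big|\,\dd\theta&\;\leq\;C\alpha n,\label{eq: s2}\\
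\int_\Theta\int_0^1\sum_j\big|\partial_jf(g_\theta+t+v)-\partial_jF(g_\theta+v)\big|^2\,\dd t\,\dd\theta&\;\leq\;C(\eps\ell^2)^{3/2}n.\label{eq: s3}
\end{align}
\end{proposition}

\begin{proof}
We first convolve $f$ with a narrow mollifier on $\R^{\bar Q}$. This preserves Lemma \ref{lem: f}(i), the bound (ii) for increments at most $4$, and the bound $\partial^2f/\partial g(x)^2\leq C\eps$ for $x\in Q$. The mollified function and its derivatives in $g|_Q$ converge, locally boundedly, at every $g$ with no integer value on $\partial Q$. So it suffices to treat a smooth $f$ with these three properties.

Write $f_x$ and $f_{xx'}$ for the partial derivatives. Submodularity gives $f_{xx'}\leq0$ for $x\neq x'$. Put $J_{xx'}(g):=-\int_0^1f_{xx'}(g+t)\,\dd t\geq0$ for $x\neq x'$, and $J_{xx}:=0$. Since $F$ is invariant under constant shifts, the rows of its Hessian sum to zero. Therefore
\begin{equation}\label{eq: laplacian}
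D^2F[w,w']\;=\;\frac12\sum_{x,x'\in\bar Q}J_{xx'}\,\big(w(x)-w(x')\big)\big(w'(x)-w'(x')\big),
\end{equation}
and $\sum_{x'}J_{xx'}\leq C\eps$ for $x\in Q$. This proves convexity. For a $1$-Lipschitz function $w$, the Laplacian of $\theta\mapsto F(g_\theta+w)$ equals $\frac12\sum J_{xx'}|x-x'|^2$. Integrate it against a smooth cutoff supported in $[-3,3]^2$, move both derivatives to the cutoff, and use $|F|\leq CL^2$. One obtains the sum rule
\begin{equation}\label{eq: sum rule}
\int_{[-2,2]^2}\sum_{x,x'}J_{xx'}(g_\theta+w)\,|x-x'|^2\,\dd\theta\;\leq\;CL^2.
\end{equation}
Now $\sum_j|\beta_j(x)-\beta_j(x')|\leq C|x-x'|/\ell$ and $L^2\leq4n\ell^2$. Hence \eqref{eq: s1} and \eqref{eq: s2} follow from Taylor's formula, \eqref{eq: laplacian}, and \eqref{eq: sum rule} with $w=rv$, $|r|\leq1$.

For \eqref{eq: s3}, fix $x\in Q$ and an integer $k\neq0$. The $k$-th Fourier coefficient of $t\mapsto f_x(g_\theta+t+v)$ equals $e^{2\pi ik\theta\cdot x}c_{x,k}(\theta)$, where
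\[
c_{x,k}(\theta)\;:=\;\int_0^1f_x(g_\theta-\theta\cdot x+t+v)\,e^{-2\pi ikt}\,\dd t.
\]
The $t$-derivative of $f_x$ is $\sum_{x'}f_{xx'}\leq C\eps$ and has mean zero. So its $L^1$-norm is at most $C\eps$, and $|c_{x,k}|\leq C\eps/|k|$. Furthermore
\[
|\nabla_\theta c_{x,k}|\;\leq\;\sum_{x'}J_{xx'}(g_\theta+v)\,|x-x'|.
\]
Let $m_x$ be the integral of the right-hand side over $[-2,2]^2$. The Cauchy--Schwarz inequality and \eqref{eq: sum rule} give $\sum_{x\in Q}m_x\leq C\eps^{1/2}L^2$. Take a smooth $\chi\geq1_\Theta$ supported in $[-2,2]^2$. For $x\neq x'$ in $Q$, an integration by parts shows that
\[
\Big|\int\chi(\theta)\,e^{2\pi ik\theta\cdot(x-x')}c_{x,k}\,\overline{c_{x',k}}\,\dd\theta\Big|\;\leq\;\frac{C\eps\,(\eps+m_x+m_{x'})}{k^2\,|x-x'|}.
\]
Apply Parseval's identity in $t$, and sum over $k\neq0$ and over all $x,x'$ lying in the same square. Since $\sum_{x'}|x-x'|^{-1}\leq C\ell$ within a square, the left-hand side of \eqref{eq: s3} is at most $C\eps^2L^2+C\eps^{3/2}\ell L^2\leq C(\eps\ell^2)^{3/2}n$.
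\end{proof}

\begin{remark}
That submodularity and shift invariance imply convexity is the basic fact about $L$-convex functions \cite{Mur}. The expression of the stiffness as the second moment of $J$ is a lattice form of the capillary sum rules of Triezenberg--Zwanzig \cite{TZ} and Wertheim \cite{Wer}. \hfill$\blacktriangleleft$
\end{remark}

\section{The entropy cost of confinement}\label{sec: entropy}

We now turn to the proof of Theorem \ref{thm 1}. The quantity to be estimated is the cost of the marks per unit area and unit density,
\[
G_\eps(\theta)\;:=\;\frac{F_\eps(g_\theta)-F_0(g_\theta)}{\eps L^2}\;\geq\;0.
\]
We show that it grows by a fixed amount when $\eps$ is halved.

\medskip

Put $\Delta_\eps:=f_\eps-f_0$, which is nondecreasing in $\eps$. The $\omega$-marginal of $\nu_{\eps,g}$ has density $e^{\Delta_\eps-V}$ with respect to $\nu_{0,g}$. Its relative entropy is therefore $\KL=\Delta_\eps-\E V\geq0$. Comparing with \eqref{eq: der eps}, one finds
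\begin{equation}\label{eq: entropy identity}
\Delta_\eps-\eps\,\partial_\eps\Delta_\eps\;=\;\KL-\E\sum_\gamma d_\gamma,\qquad d_\gamma:=a_\gamma\pi^-_\gamma+b_\gamma\pi_\gamma^++\log k_\gamma.
\end{equation}
The sum runs over the clusters not meeting $\partial\Lambda$, because the two contributions of a boundary cluster cancel. We first show that this sum is small.

\smallskip

Fix $\theta\in\Theta$, $t\in\R$ and $v$ as in \eqref{eq: bumps}, and write
\[
g^0:=g_\theta+t,\qquad g:=g^0+v,\qquad s_u^0:=z-g^0(x),\qquad m:=\log(1/\eps).
\]
The layer $\Sigma:=\{u\in\Lambda\cup\partial\Lambda:|s^0_u|\leq R+1\}$ has at most $CL^2$ vertices. A cluster avoiding $\Sigma$ has $a_\gamma=0$ or $b_\gamma=0$, and hence $d_\gamma=0$. A cluster that meets $\Sigma$ but not $\partial\Lambda$ is called \emph{small} if $|\gamma|\leq m^{12}$, and \emph{large} otherwise. The \emph{default sign} of a large cluster is the sign of $\sum_{u\in\gamma}(\psi(s_u^0)-\psi(-s_u^0))$, taken to be $+1$ if the sum vanishes. It does not depend on $v$. A large cluster is \emph{exceptional} if $\sigma_\gamma$ differs from its default sign.

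\begin{lemma}\label{lem: clusters}
For $0<\eps\leq c$ one has, under $\nu_{\eps,g}$ and with $\Delta=\Delta_\eps(g)$,
\begin{gather}
\E\sum_\gamma d_\gamma+\E\,\#\{\text{exceptional clusters}\}\;\leq\;Cm^{-3}\Delta+Cm^{-1}\eps^{3/2}L^2,\label{eq: c1}\\
\eps\,\E\sum_{\gamma\text{ small}}|\sigma_\gamma|\,|\gamma|\;\leq\;C\eps^{3/2}L^2,\qquad\eps\,\partial_\eps f_\eps(g)\;\leq\;2\Delta+C\eps^{3/2}L^2.\label{eq: c2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq: pi} and \eqref{eq: k}, $\pi^+\leq a$ and $\pi^-\leq b$, so that $d_\gamma\leq2ab$. Also $a+\log k\leq-\log\pi^-$ and $b+\log k\leq-\log\pi^+$, which gives
\begin{equation}\label{eq: d}
d_\gamma\;\leq\;-\pi^+\log\pi^+-\pi^-\log\pi^-\;\leq\;1.
\end{equation}
A small cluster has $a,b\leq C\eps m^{24}$. The small clusters thus contribute at most $C\eps^2m^{48}L^2$ to \eqref{eq: c1}, and the first bound in \eqref{eq: c2} follows as well.

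Call a large cluster \emph{decided} if $|a-b|>m^3+2\eps|\gamma|$. Since $|\psi'|\leq1$ and $|v|\leq1$, its default sign is then the sign of $a-b$. If for instance $a>b$, then $1-\pi^+=e^{-a}/k\leq e^{b-a}\leq e^{-m^3}$. By \eqref{eq: d}, the decided clusters contribute at most $C\eps^2L^2$ to \eqref{eq: c1}.

Every other large cluster contributes at most $2$, so it remains to count them. Since $\psi(0)\geq8$, we have $a+b\geq8\eps|\gamma|$, and they satisfy $|a-b|\leq m^3+(a+b)/4$. If $a+b\geq4m^3$, then $\min(a,b)\geq m^3$ and $-\log k_\gamma\geq m^3/2$. The expected number of such clusters is at most $2m^{-3}\E V\leq2m^{-3}\Delta$. If $a+b<4m^3$, then $\pi^0\geq e^{-4m^3}$. By Proposition \ref{prop: thin}(i), the expected number of such clusters is at most
\[
e^{4m^3}\sum_{u\in\Sigma}\nu_{\eps,g}\big(\sigma_u=0,\ |\gamma_u|>m^{12}\big)\;\leq\;CL^2e^{4m^3-cm^4}\;\leq\;C\eps^2L^2.
\]
This proves \eqref{eq: c1}. The last bound follows from \eqref{eq: entropy identity}, \eqref{eq: c1} and $\KL\geq0$.
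\end{proof}

The relative entropy in \eqref{eq: entropy identity} will be bounded below by showing that the signs $\xi_j$ of the bumps can be guessed from $\omega$.

\begin{proposition}\label{prop: one scale}
There is $c_0=c_0(p,q)>0$ with the following property. Let $\alpha\in(0,1]$, $\lambda\geq C$, $0<\eps_0\leq c$ and $L\geq2(\lambda/\eps_0)^{1/2}$. Then
\[
G_{\eps_0}(\theta)\;\geq\;\Big(1-\frac C{\log^2\eps_0}-\frac C{\lambda h^2}\Big)G_{2\eps_0}(\theta)+\frac{c_0-\mathcal E(\theta)}\lambda,\qquad\theta\in\Theta,
\]
for a function $\mathcal E\geq0$ with $\int_\Theta\mathcal E\,\dd\theta\leq C\big(\alpha^2+\alpha^{-1}\lambda^{-1/4}+\alpha^{-1}\lambda\,\eps_0^{1/2}\big)$.
\end{proposition}

\begin{proof}
Take $\ell:=\lceil(\lambda/\eps_0)^{1/2}\rceil$ in \eqref{eq: bumps} and let $\eps\in[\eps_0,2\eps_0]$. Then $\eps\ell^2$ is comparable to $\lambda$, and $n$ is comparable to $\eps L^2/\lambda$. For fixed $\theta$ and $t$, choose $\xi$ uniformly at random, and then sample $\omega$ and the marks from $\nu_{\eps,g}$ with $g=g^0+v$. In this proof $\E$ includes the average over $\xi$, and $\Delta=\Delta_\eps(g)$.

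\smallskip
\emph{Step 1: reduction to single bumps.} For $u\in\Sigma$, let $\zeta_u:=\sigma_u$ if $\gamma_u$ is exceptional and $u$ is its first vertex in $\Sigma$, in some fixed order. Otherwise let $\zeta_u:=*$. We bound the Shannon entropy of $\zeta_u$ by its cross entropy with the law that gives mass $\eps^2$ to each of the three signs. By \eqref{eq: c1},
\[
\Ent(\zeta)\;\leq\;2m\,\E\,\#\{\text{exceptional clusters}\}+C\eps^2L^2\;\leq\;Cm^{-2}\,\E\Delta+C\eps^{3/2}L^2.
\]
The measure $\nu_{0,g}$ does not depend on $\xi$, since $v=0$ on $\partial Q$. So the average of $\KL$ is at least the mutual information $I(\xi;\omega)$. As the $\xi_j$ are independent,
\begin{equation}\label{eq: information}
\E\,\KL\;\geq\;I(\xi;\omega,\zeta)-\Ent(\zeta)\;\geq\;\sum_jI(\xi_j;\omega,\zeta)-\Ent(\zeta).
\end{equation}

\emph{Step 2: a test for $\xi_j$.} Only clusters meeting $\Sigma$ contribute to $Y_j(g^0)$. Let $\hat Y_j$ be the same sum with the small clusters omitted. It is a function of $(\omega,\zeta)$. The fundamental theorem of calculus gives
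\[
\xi_j\big(Y_j(g)-Y_j(g^0)\big)\;=\;S_j^{(1)}-S_j^{(2)},
\]
where
\[
S_j^{(i)}\;:=\;\eps\alpha\sum_u\beta_j(x)^2\,|\sigma_u|\int_0^1\psi_i\big(-\sigma_u(s_u^0-rv(x))\big)\,\dd r.
\]
Clearly $0\leq S_j^{(1)}\leq C_1\alpha\lambda$. The region $\{\beta_j=1,\ |s^0_u|\leq R-2\}$ contains $c\ell^2$ disjoint translates of $B(r_0)$, and on it the integrand for $i=1$ is at least $c$ when $\sigma_u\neq0$. Proposition \ref{prop: thin}(ii) therefore gives $\E S_j^{(1)}\geq c_1\alpha\lambda$. Only vertices with $-\sigma_us_u\geq2h-1$ contribute to $S_j^{(2)}$. By \eqref{eq: psi}, \eqref{eq: der eps} and \eqref{eq: c2},
\begin{equation}\label{eq: S2}
\sum_j\E S_j^{(2)}\;\leq\;C\alpha h^{-2}\,\E\big[\eps\,\partial_\eps f_\eps(g)\big]\;\leq\;C\alpha h^{-2}\big(\E\Delta+\eps^{3/2}L^2\big).
\end{equation}

Let $\tau_j$ be the truncation to $[-1,1]$ of $(\partial_jF_\eps(g_\theta)-\hat Y_j)/(C_1\alpha\lambda)$, and define the error
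\[
\varrho_j\;:=\;\hat Y_j-\partial_jF_\eps(g_\theta)+\xi_jS_j^{(1)}.
\]
Truncation is odd and $1$-Lipschitz, so $\xi_j\tau_j\geq(S_j^{(1)}-|\varrho_j|)/(C_1\alpha\lambda)$. Put $\kappa:=c_1/C_1$. The variational formula for relative entropy and $\cosh\kappa\leq e^{\kappa^2/2}$ imply
\begin{equation}\label{eq: test}
I(\xi_j;\omega,\zeta)\;\geq\;\kappa\,\E[\xi_j\tau_j]-\frac{\kappa^2}2\;\geq\;\frac{\kappa^2}2-\frac{C\,\E|\varrho_j|}{\alpha\lambda}.
\end{equation}

\emph{Step 3: the error.} We decompose
\begin{align*}
\varrho_j\;=\;&\big(\hat Y_j-Y_j(g^0)\big)+\xi_jS_j^{(2)}+\big(Y_j(g)-\partial_jf_\eps(g)\big)\\
&+\big(\partial_jf_\eps(g)-\partial_jF_\eps(g_\theta+v)\big)+\big(\partial_jF_\eps(g_\theta+v)-\partial_jF_\eps(g_\theta)\big).
\end{align*}
The first two terms are controlled by \eqref{eq: c2} and \eqref{eq: S2}. For the third, \eqref{eq: der g} and the convexity of $F_\eps$ give, for each $\xi$,
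\[
\int_0^1\Var Y_j(g)\,\dd t\;\leq\;C\lambda-\partial_j^2F_\eps(g_\theta+v)\;\leq\;C\lambda.
\]
The last two are controlled by \eqref{eq: s3} and \eqref{eq: s2}. After taking expected absolute values, summing over $j$ and integrating over $t\in[0,1]$ and $\theta\in\Theta$, the last three terms contribute at most $Cn(\lambda^{1/2}+\lambda^{3/4}+\alpha)\leq Cn\lambda^{3/4}$.

\smallskip
\emph{Step 4: conclusion.} Define $\bar G_\eps(\theta):=(\eps L^2)^{-1}\int_0^1\E\Delta\,\dd t$. Combining \eqref{eq: entropy identity}, \eqref{eq: c1}, \eqref{eq: information}, \eqref{eq: test} and Step 3, one arrives at
\[
-\eps\,\partial_\eps\bar G_\eps\;\geq\;\frac{c-\mathcal E_\eps}\lambda-C\Big(\frac1{m^2}+\frac1{\lambda h^2}\Big)\bar G_\eps,
\]
where $\mathcal E_\eps\geq0$ and $\int_\Theta\mathcal E_\eps\,\dd\theta\leq C\alpha^{-1}(\lambda^{-1/4}+\lambda\eps^{1/2})$. Integrate against $\dd\eps/\eps$ over $[\eps_0,2\eps_0]$, using $\bar G_\eps\leq2\bar G_{2\eps_0}$. This gives the asserted inequality with $\bar G$ in place of $G$. Finally, $v$ has a symmetric law and $F_\eps$ is convex, so $\bar G_\eps\geq G_\eps$. By \eqref{eq: s1},
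\[
\int_\Theta(\bar G_{\eps_0}-G_{\eps_0})\,\dd\theta\;\leq\;\frac{C\alpha^2n}{\eps_0L^2}\;\leq\;\frac{C\alpha^2}\lambda.
\]
Adding $\lambda(\bar G_{\eps_0}-G_{\eps_0})$ to the error function completes the proof.
\end{proof}

\begin{corollary}\label{coro: scales}
For every $\delta>0$ there are $c_\delta>0$ and $N_\delta$ with the following property. Let $N\geq N_\delta$ be an integer, $h=\sqrt N$ and $L\geq4^N$. Then $G_{4^{-N}}(\theta)\geq c_\delta N$ for all $\theta\in\Theta$ outside a set of measure at most $\delta$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop: one scale} with $\eps_0=2^{-k}$ for $N<k\leq2N$, and call the error functions $\mathcal E_k$. Choose $\alpha$ small, then $\lambda$ large, and then $N_\delta$ large, so that $\int_\Theta\mathcal E_k\leq c_0\delta/4$ for all these $k$. The product of the prefactors is at least $1-C/N-C/\lambda$, which we may assume to exceed $1/2$. Since $G_{2^{-N}}\geq0$, iteration gives
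\[
G_{4^{-N}}\;\geq\;\frac1\lambda\sum_{k=N+1}^{2N}\Big(\frac{c_0}2-\mathcal E_k\Big).
\]
By Markov's inequality, $\sum_k\mathcal E_k\leq c_0N/4$ outside a set of measure $\delta$.
\end{proof}

It remains to remove the marks and the average over the offset.

\begin{lemma}\label{lem: transfer}
For all $\theta\in\Theta$, $t_0\in\R$, $y>0$ and $\eps\in(0,1]$,
\[
\log\mu_{L,\theta,t_0}\big(\Vol\leq yL^2\big)\;\leq\;-\eps L^2\big(G_\eps(\theta)-5hy-C\big)+CL.
\]
\end{lemma}

\begin{proof}
For $t\in[t_0,t_0+1]$, let $g$ equal $g_\theta+t$ on $Q$ and $g_\theta+t_0$ on $\partial Q$, so that $\nu_{0,g}=\mu_{L,\theta,t_0}$. For a cut $U$, \eqref{eq: k} and \eqref{eq: psi} give
\[
V\;\leq\;\sum_{\gamma\subset U}b_\gamma+\sum_{\gamma\not\subset U}a_\gamma\;\leq\;5h\eps\,|(U\,\triangle\,\HH)\cap\Lambda|+C\eps L^2.
\]
Indeed, a vertex at vertical distance more than $R+1$ from the plane contributes only if it lies in $U\,\triangle\,\HH$. Since $\mu_{L,\theta,t_0}(e^{-V})=e^{-\Delta_\eps(g)}$, it follows that
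\[
\log\mu_{L,\theta,t_0}\big(\Vol\leq yL^2\big)\;\leq\;-\Delta_\eps(g)+\eps L^2(5hy+C).
\]
The boundary marks of $g$ and $g_\theta+t$ differ at no more than $4L$ vertices. Each of these has a single edge, and its mark is irrelevant when that edge is closed. The FKG inequality, applied for fixed marks, therefore gives $|\Delta_\eps(g)-\Delta_\eps(g_\theta+t)|\leq CL$. Now integrate over $t$.
\end{proof}

\medskip
\noindent
{\bf Proof of Theorem \ref{thm 1}.}
\begin{proof}
Given $\delta$ and $y\geq1$, let $N:=\lceil C'_\delta y^2\rceil$. Here $C_\delta'$ is so large that $N\geq N_\delta$ and
\begin{equation}\label{eq: choice}
c_\delta N-5\sqrt N\,y-C\;\geq\;2.
\end{equation}
Take $h=\sqrt N$ and $\eps=4^{-N}$. For $L\geq C4^N$, Corollary \ref{coro: scales} and Lemma \ref{lem: transfer} give
\[
\sup_t\,\log\mu_{L,\theta,t}\big(\Vol\leq yL^2\big)\;\leq\;-2\eps L^2+CL\;\leq\;-4^{-N}L^2
\]
outside a set of slopes of measure $\delta$. It suffices to choose $C_\delta$ such that $e^{C_\delta y^2}\geq C4^N$ for all $y\geq1$.
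\end{proof}

\section{On the thermodynamic limit}\label{sec: limit}

The exceptional set of Corollary \ref{coro: scales} may move with $L$. To obtain a statement for a fixed slope, we show that $G_\eps(\theta)$ converges as $L\to\infty$. The dependence on $L$ is now indicated by a superscript.

\begin{proposition}\label{prop: limit}
For all $\theta\in\Theta$, $h\geq R$ and $\eps\in[0,1]$, the sequence $L^{-2}F^L_\eps(g_\theta)$ has a finite limit.
\end{proposition}

\begin{proof}
Place $\lfloor L/(\ell+1)\rfloor^2$ squares of side $\ell$ in $Q$, separated by corridors of width one. At most $C(L^2/\ell+L\ell)$ sites of $\bar Q$ remain uncovered. Give each vertex above an uncovered site the sign of its side of the plane $g_\theta+t$. Consider the following three events:
\begin{enumerate}[(a)]
\item in each cylinder over a square, with its boundary marked by these signs, no cluster has marks of both signs;
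\item no uncovered vertex carries a mark opposite to its sign;
\item all edges joining uncovered vertices of opposite signs are closed.
\end{enumerate}
Together they imply that no cluster of $\Lambda$ has marks of both signs, as one sees by splitting an open path at its uncovered vertices.

For fixed marks, (a) and (c) are decreasing events. By the comparison of boundary conditions, the probability of (a) is at least the product of the corresponding probabilities in the wired cylinders. Events (b) and (c) cost a factor at most $e^C$ for each uncovered site. A translation of a square only shifts the offset $t$. The FKG inequality and integration over $t$ thus yield
\[
F^L_\eps(g_\theta)\;\leq\;(L/\ell)^2\,F_\eps^\ell(g_\theta)+C(L^2/\ell+L\ell).
\]
Divide by $L^2$, take the upper limit in $L$, and then the lower limit in $\ell$.
\end{proof}

\medskip
\noindent
{\bf Proof of Theorem \ref{thm 2}.}
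\begin{proof}
It suffices to treat each integer $y\geq1$. Fix $\delta>0$ and choose $N$, $h$, $\eps$ as in the proof of Theorem \ref{thm 1}. By Proposition \ref{prop: limit}, $G^L_\eps$ converges pointwise to a function $G^\infty_\eps$. Corollary \ref{coro: scales} and Fatou's lemma show that $\{G_\eps^\infty<c_\delta N\}$ has measure at most $\delta$. For every other slope, Lemma \ref{lem: transfer} and \eqref{eq: choice} bound the upper limit in the theorem by $-2\eps$. The slopes for which the conclusion fails thus lie in a set of measure at most $\delta$, and $\delta$ is arbitrary.
\end{proof}

We close with the spin formulation of the two theorems.

\begin{corollary}
Let $q\geq2$ be an integer and assume {\rm(LU)}. Consider the $q$-state Potts model on $\Lambda$ at the temperature corresponding to $p$, with colour $1$ on $\partial\Lambda\cap\HH$ and colour $2$ on $\partial\Lambda\setminus\HH$. Theorems \ref{thm 1} and \ref{thm 2} hold for this measure, if the minimum in \eqref{eq: vol} is taken over all sets $U$ with $U\cap\partial\Lambda=\HH\cap\partial\Lambda$ such that every edge leaving $U$ joins two different colours.
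\end{corollary}

\begin{proof}
In the Edwards--Sokal coupling \cite{Gri}, the edge configuration has the law $\mu_{L,\theta,t}$, and edges joining different colours are closed. Hence every such $U$ is a cut.
\end{proof}

\appendix
\section{}

In this appendix, we prove Proposition \ref{prop: thin}. By Remark \ref{rem: limit} we may work in $\Lambda_M$, with $\partial\Lambda_M\subset A\cup B$ and $\mu=\phi_M(\,\cdot\,|A\nc B)$. Let $\K^+$ and $\K^-$ be the unions of the clusters meeting $A$ and $B$, respectively. We use two instances of the domain Markov property. Given $\K^-$, the edges not touching $\K^-$ follow the random-cluster measure with the remaining boundary vertices wired, with no further conditioning. Given $\K=\K^+\cup\K^-$, the edges not touching $\K$ follow the free random-cluster measure.

For $u\notin\K$, let $T$ be the number of edges between $\gamma_u$ and $\K$. We show that $T$ can be neither large nor small. The first lemma is a version of the fluctuation argument of Aizenman, Kesten and Newman \cite{AKN}, with independence replaced by monotonicity. For related two-arm bounds with $q>1$, see \cite{DIV}.

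\begin{lemma}\label{lem: many}
For all $n,j\geq1$ one has $\mu(u\notin\K,\ |\gamma_u|\leq n,\ T\geq j)\leq4\exp(-cj^2/n)$.
\end{lemma}

\begin{proof}
By symmetry it suffices to bound by $2\exp(-cj^2/n)$ the probability that at least $j/2$ of these edges end in $\K^+$. Condition on $\K^-\not\ni u$, and let $\mu'$ be the resulting random-cluster measure on the edges not touching $\K^-$. Explore $\gamma_u$ by revealing, one at a time, the edges $e_1,e_2,\dots$ of this graph that touch the part already found. Stop when $\gamma_u$ is exhausted or after $6n$ steps.

Let $p_i\geq p_0$ be the probability that $e_i$ is open given the previous steps. Let $\tilde p_i$ be the same probability when $\K^+$ is also given. Then
\[
X:=\sum_i\big(\omega(e_i)-p_i\big),\qquad\tilde X:=\sum_i\big(\omega(e_i)-\tilde p_i\big)
\]
are the final values of two martingales, in their respective filtrations, with at most $6n$ increments bounded by $1$.

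Suppose that $\K^+=D\not\ni u$. For the edges met by the exploration, conditioning on $\K^+=D$ amounts to conditioning $\mu'$ on all edges touching $D$ being closed. So $\tilde p_i\leq p_i$ by the FKG inequality, and $\tilde p_i=0$ if $e_i$ touches $D$. On the event in question the exploration is completed, and hence $\tilde X-X\geq p_0j/2$. One of $\tilde X$ and $-X$ is then at least $p_0j/4$, and Azuma's inequality applies.
\end{proof}

\begin{lemma}\label{lem: few}
For all $n\geq1$ one has $\mu(u\notin\K,\ |\gamma_u|\geq n,\ T\leq cn^{2/3})\leq C\exp(-cn^{2/3})$.
\end{lemma}

\begin{proof}
Condition on $\K\not\ni u$. Fix a large $r$, to be chosen below, and assume $n>|B(3r)|$. Let $\mathcal Y$ be the set of $w\in\Z^3$ whose cell $rw+\{0,\dots,r-1\}^3$ meets $\gamma_u$. Let $\Gamma$ be the set of neighbours of $\mathcal Y$ in the infinite component of its complement. Since $\mathcal Y$ is connected, $\Gamma$ is connected for the sup-norm adjacency \cite{Tim}. It surrounds the cell of $u$, so there are at most $C_0^k$ possible sets $\Gamma$ of size $k$, with $C_0$ absolute. The Loomis--Whitney inequality gives $|\Gamma|\geq|\mathcal Y|^{2/3}\geq n^{2/3}/r^2$.

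For $w\in\Gamma$, the cluster $\gamma_u$ misses the cell of $w$ but contains a path of diameter at least $r$ in $rw+B(3r)$. This cube is therefore not good. Put $B_w:=rw+B(6r)$. The cubes $B_w$ with $w$ in a given class modulo $13\Z^3$ are disjoint. If $B_w$ meets $\gamma_u$ but not $\K$, then it lies in $\Lambda_M\setminus\K$, because $\partial\Lambda_M\subset\K$.

Let $\eta(r)$ be the supremum over boundary conditions of the probability that $B(3r)$ is not good. The probability that $|\Gamma|=k$ and at least half of its cubes $B_w$ miss $\K$ is at most $C_0^k\,\eta(r)^{k/(2\cdot13^3)}$. By (LU) we can fix $r$ so that this is at most $e^{-k}$. Outside an event of probability $Ce^{-cn^{2/3}}$, some class then contains at least $j:=\lceil cn^{2/3}\rceil$ cubes meeting both $\gamma_u$ and $\K$.

Fix a class and explore $\gamma_u$ edge by edge, in the following order. When a vertex is found for the first time in a cube of the class that meets $\K$, take a shortest path inside that cube from this vertex to $\K$. Reveal its edges, other than the last one, until a closed edge is found. These edges lie in $\Lambda_M\setminus\K$, none of them was revealed before, and there are at most $36r$ of them. So they are all open with conditional probability at least $p_0^{36r}$. In that case the cube contains an edge between $\gamma_u$ and $\K$. By a binomial estimate, the probability that $j$ such trials take place and fewer than $p_0^{36r}j/2$ succeed is at most $e^{-cj}$. Summing over the $13^3$ classes finishes the proof.
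\end{proof}

\noindent
{\bf Proof of Proposition \ref{prop: thin}.}
\begin{proof}
Lemmas \ref{lem: many} and \ref{lem: few} give
\[
\mu\big(u\notin\K,\ n\leq|\gamma_u|\leq2n\big)\;\leq\;C\exp(-cn^{1/3}),
\]
and (i) follows by summing over dyadic ranges.

For (ii), let $r$ be large and consider a translate of $B(6r)$ inside $\Lambda_M$. Given that it misses $\K$, the concentric translate of $B(3r)$ is good with probability at least $1/2$. It then contains a vertex $u\notin\K$ with $|\gamma_u|\geq r$. By (i), the probability of missing $\K$ is thus at most $Cr^3\exp(-cr^{1/3})$. This is below $1/2$ for large $r$, and we take $r_0:=6r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} R. Ahlswede, D. E. Daykin, \emph{An inequality for the weights of two families of sets, their unions and intersections}, Z. Wahrsch. Verw. Gebiete 43 (1978).

\bibitem{AKN} M. Aizenman, H. Kesten, C. M. Newman, \emph{Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation}, Comm. Math. Phys. 111 (1987).

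\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om, J. Kahn, \emph{Some conditional correlation inequalities for percolation and related processes}, Random Structures Algorithms 29 (2006), Section 2.1; arXiv:math/0408176.

\bibitem{Bod} T. Bodineau, \emph{Slab percolation for the Ising model}, Probab. Theory Related Fields 132 (2005).

\bibitem{BEF} J. Bricmont, A. El Mellouki, J. Fr\"ohlich, \emph{Random surfaces in statistical mechanics: roughening, rounding, wetting,\dots}, J. Stat. Phys. 42 (1986).

\bibitem{CL} J. Chen, E. Lubetzky, \emph{Extrema of 3D Potts interfaces}, Comm. Math. Phys. 405 (2024).

\bibitem{Dob} R. L. Dobrushin, \emph{Gibbs state describing coexistence of phases for a three-dimensional Ising model}, Theory Probab. Appl. 17 (1972).

\bibitem{DIV} H. Duminil-Copin, D. Ioffe, Y. Velenik, \emph{A quantitative Burton--Keane estimate under strong FKG condition}, Ann. Probab. 44 (2016).

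\bibitem{GG} G. Gielis, G. Grimmett, \emph{Rigidity of the interface in percolation and random-cluster models}, J. Stat. Phys. 109 (2002).

\bibitem{Giu} A. Giuliani, \emph{Scaling limits and universality of Ising and dimer models}, Proceedings of the ICM 2022.

\bibitem{Gri} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{GM} G. R. Grimmett, J. M. Marstrand, \emph{The supercritical phase of percolation is well behaved}, Proc. Roy. Soc. London Ser. A 430 (1990).

\bibitem{LO} P. Lammers, S. Ott, \emph{Delocalisation and absolute-value-FKG in the solid-on-solid model}, Probab. Theory Related Fields 188 (2024).

\bibitem{LL} B. Laslier, E. Lubetzky, \emph{GFF for 3D Ising interfaces in three moves of Tetris}, arXiv:2611.16943.

\bibitem{Mur} K. Murota, \emph{Discrete Convex Analysis}, SIAM, 2003.

\bibitem{OS} S. Ott, F. Schweiger, \emph{Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt}, preprint (2025).

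\bibitem{Pis} \'A. Pisztora, \emph{Surface order large deviations for Ising, Potts and percolation models}, Probab. Theory Related Fields 104 (1996).

\bibitem{PPS} D. Polo Ojito, E. Prodan, T. Stoiber, \emph{Invariant measures on the transversal hull of cone semigroups and some applications}, preprint (2025).

\bibitem{She} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\bibitem{Tim} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013).

\bibitem{TZ} D. G. Triezenberg, R. Zwanzig, \emph{Fluctuation theory of surface tension}, Phys. Rev. Lett. 28 (1972).

\bibitem{Vel} Y. Velenik, \emph{Localization and delocalization of random interfaces}, Probab. Surv. 3 (2006).

\bibitem{Wer} M. S. Wertheim, \emph{Correlations in the liquid--vapor interface}, J. Chem. Phys. 65 (1976).

\end{thebibliography}

\end{document}
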